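\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ep}{\epsilon}
\newcommand{\ub}{\underline b}
\newcommand{\Leb}{\operatorname{Leb}}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Stochastic stability of quadratic maps\\ under discrete noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a sufficient condition for the strong stochastic stability of non-uniformly expanding quadratic maps under additive noise that need not have a density. It yields an absolutely continuous physical measure with positive Lyapunov exponent at every small noise level, for a whole interval of parameters.

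As an application, almost every non-regular real quadratic map is stochastically stable under a class of finitely supported noises. This class contains the uniform distribution on any long enough arithmetic progression. The proof combines random hyperbolic times with an arithmetic estimate for orbits that hit the critical point.
\end{abstract}

\section{Introduction}

A chaotic system is usually described through the statistics of its typical orbits. Such a description is of little use unless it survives small errors made at each iteration, and this is the question of stochastic stability. Here we study it when the errors take only finitely many values, as those drawn by a computer do.

The basic examples with a critical point are the real quadratic maps. Jakobson \cite{J} showed that a positive measure set of them have an absolutely continuous invariant probability; see also Benedicks and Carleson \cite{BC}. Stochastic stability was proved for classes of such maps by Katok and Kifer \cite{KK}, Benedicks and Young \cite{BY}, and Baladi and Viana \cite{Ba}. The most general of these one-dimensional results is that of Shen \cite{Sh}, for maps with summable critical orbits. Alves and Ara\'ujo \cite{AA} treated non-uniformly expanding maps in any dimension by means of random hyperbolic times, and Alves and Vilarinho \cite{AV} obtained convergence of the densities in that setting.

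In all these works the noise has a density. For instance, \cite{Sh} requires that a step of size $\ep$ fall in any Borel set $E$ with probability at most $C(\Leb(E)/\ep)^{1/C}$. The results on positive exponents in \cite{LS,BlY} also use a density. Its role is to make deep returns to the critical point unlikely, whatever the past of the orbit.

Noise with atoms offers no such protection. Nothing obvious prevents the random critical orbit from being caught in a finite set containing the critical point, exactly or up to a tiny error. Distances to that set would then be squared at each return. The results we know for finitely many maps with critical points either assume the sign of the Lyapunov exponent \cite{St,AS}, or concern special systems whose critical orbits are governed by common fixed points \cite{AGH,HK}. To our knowledge, it was open whether any quadratic map with an absolutely continuous invariant probability is stochastically stable under some finitely supported noise.

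We show that almost every non-regular quadratic map is, for an explicit class of noises. Neither parameters near the given map nor noise levels have to be discarded.

\subsection{Statement of results}

Let $f_b(x)=b-x^2$. A parameter is \emph{regular} if the map has an attracting cycle. We denote by $\mathcal S$ the set of $a_*\in(1,2)$ such that, for $f=f_{a_*}$ and some $H\ge1$,
\begin{equation}\label{e.S}
|Df^n(a_*)|\ge H^{-1}e^{n/H}\quad\text{and}\quad |f^n(0)|\ge H^{-1}n^{-H}\qquad\text{for all } n\ge1 .
\end{equation}
This set contains the parameters in $(1,2)$ whose critical point is strictly preperiodic. By Avila and Moreira \cite[Theorems A and B]{AM}, it contains Lebesgue almost every non-regular parameter in $(1,2)$.

Fix $a_*\in\mathcal S$ and $I=[-\beta,\beta]$, where $a_*<\beta<(1+\sqrt{1+4a_*})/2$. Then $I\subset(-2,2)$, and $f_b(I)\subset I$ for all $b$ near $a_*$. Given a Borel probability $\eta$ on $[-1,1]$ and a noise level $\ep>0$, we consider the \emph{random orbits}
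\begin{equation}\label{e.orbit}
x_0=x,\qquad x_{n+1}=a+\ep\xi_n-x_n^2 ,
\end{equation}
where the $\xi_n$ are independent with law $\eta$. A probability $\mu$ on $I$ is \emph{stationary} if $\mu=\int (f_{a+\ep\xi})_*\mu\,d\eta(\xi)$.

\subsubsection{Non-concentrating noise}

We say that $\eta$ is \emph{non-concentrating} if it is not a Dirac mass and the following holds for all small $\ep>0$. For each $R\ge(\log\ep)^2$ there is an integer $1\le\ell\le R$ such that
\begin{equation}\label{e.NC}
\eta^\NN\big(|x_\ell|\le e^{-R}\big)\le R^{-100}\qquad\text{for all } a,x\in[-2,2].
\end{equation}

\begin{maintheorem}\label{t.A}
Let $a_*\in\mathcal S$ and let $\eta$ be non-concentrating. There are $\ep_0,\chi_0>0$ such that, for all $0<\ep<\ep_0$ and all $a$ with $|a-a_*|\le\ep$:
\begin{enumerate}
\item there is a unique absolutely continuous stationary probability $\mu_{a,\ep}$ on $I$;
\item for $\Leb\times\eta^\NN$ almost every $(x,\underline\xi)$ with $x\in I$, the averages $\frac1n\sum_{j<n}\delta_{x_j}$ converge weakly to $\mu_{a,\ep}$, and
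\[
\lim_{n\to\infty}\frac1n\sum_{j<n}\log|2x_j|=\chi(a,\ep):=\int\log|2y|\,d\mu_{a,\ep}(y)\ge\chi_0 .
\]
\end{enumerate}
Moreover, as $\ep\to0$, uniformly in $|a-a_*|\le\ep$, the density of $\mu_{a,\ep}$ converges in $L^1$ to that of the absolutely continuous invariant probability of $f_{a_*}$, and $\chi(a,\ep)$ converges to its Lyapunov exponent.
\end{maintheorem}

For $a=a_*$ this is what we mean by \emph{strong stochastic stability}. Some hypothesis on $\eta$ is needed. For $\eta=\delta_1$ the conclusion fails at an open and dense set of levels $\ep$, because regular parameters are open and dense \cite{GS,L}. Singular continuous laws such as the Cantor measure are easily seen to be non-concentrating (Section~\ref{s.app}).

\subsubsection{Lattice noise}

Our main application is to purely atomic laws.

\begin{maintheorem}\label{t.B}
There is an absolute constant $\theta_0>0$ with the following property. If $L\in\NN$ and $\eta$ is a probability on $\{k/L: k\in\ZZ,\ |k|\le L\}$ all of whose atoms have mass at most $\theta_0L^{-4/5}$, then $\eta$ is non-concentrating. Hence every $f_{a_*}$ with $a_*\in\mathcal S$ is strongly stochastically stable under this noise.
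\end{maintheorem}

The hypothesis holds for any law with bounded density once it is rounded to a fine enough grid. For the uniform law we also obtain persistent chaos.

\begin{maincorollary}\label{c.C}
For every large $L$ there is an open set $\mathcal U$ of pairs $(a,\ep)$, whose closure contains $\mathcal S\times\{0\}$, such that items 1 and 2 of Theorem~\ref{t.A} hold throughout $\mathcal U$ for the uniform random composition of the maps $f_{a+\ep k/L}$, $|k|\le L$. On an open and dense subset of $\mathcal U$, each of these $2L+1$ maps has an attracting cycle.
\end{maincorollary}

These results have limits. The constant $\theta_0$ is very small, and the case of two-valued noise remains open. We do not exclude singular stationary measures. For noise with a density, \cite{Sh} covers more maps than Theorem~\ref{t.A}.

The strategy comes from \cite{AA}. If the times at which a random orbit reaches a definite scale with bounded distortion have tails that are uniform in the noise, then the iterates of Lebesgue measure split into a regular part and a part of uniformly small mass. We obtain such tails as soon as the random critical orbit behaves well with probability close to one. Returns followed by a bad critical orbit are tolerated, thanks to a supermartingale estimate (Sections~\ref{s.dist} and \ref{s.stat}). The same estimate, together with \eqref{e.NC}, controls the critical orbit itself (Section~\ref{s.crit}). For lattice noise we prove \eqref{e.NC} by turning near hits of the critical point into exact hits, which we then count with the product formula (Section~\ref{s.app}).

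Several tools are borrowed. Bound periods are due to \cite{J,BC}, and the distortion sum $A_n$ is used as in Tsujii \cite{T} and \cite{Sh}. Passing from very small values of integer polynomials to exact relations is familiar from work on self-similar measures \cite{Ho,BV}. Confining bounded orbits to a few discs at each place is standard in arithmetic dynamics; see Benedetto \cite{Be}.

\section{Distortion bounds}\label{s.dist}

Throughout Sections~\ref{s.dist} and \ref{s.stat}, the letter $C$ denotes constants that depend only on $a_*$ and $I$, and ``large'' has the same dependence. We write $f=f_{a_*}$.

The orbit of $x\in\RR$ under a sequence $\ub=(b_0,b_1,\dots)$ is given by $x_0=x$ and $x_{n+1}=b_n-x_n^2$. For $z>0$ we put
\[
D_n(x)=\prod_{j<n}|2x_j|,\qquad A_n(x)=\sum_{j<n}\frac{D_j(x)}{|x_j|},\qquad Z_n(x,z)=\frac{z+A_n(x)}{D_n(x)},
\]
with $A_n=Z_n=\infty$ if $x_j=0$ for some $j<n$. When these functions are evaluated at $x_k$, the sequence is understood to be shifted $k$ times. Thus
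\begin{equation}\label{e.cocycle}
Z_{k+n}(x,z)=Z_n\big(x_k,Z_k(x,z)\big)\qquad\text{and}\qquad Z_{n+1}(x,z)\ge\frac1{2x_n^2}.
\end{equation}

\begin{lemma}\label{l.dist}
Let $(x_j)$ and $(y_j)$ be orbits under $\ub$ and $\ub'$, with $|y_0-x_0|\le s$ and $|b_j'-b_j|\le s'$. Put $h=s+s'\sum_{j=1}^n1/D_j(x)$ and assume $hA_n(x)\le1/10$. Then $4/5\le y_j/x_j\le6/5$ for $j<n$, and for $1\le j\le n$
\[
\frac23\le e^{-4hA_n(x)}\le\frac{D_j(y)}{D_j(x)}\le e^{4hA_n(x)}\le\frac32,\qquad \frac12\le\frac{A_j(y)}{A_j(x)}\le2 .
\]
\end{lemma}

\begin{proof}
Let $\Delta_j=y_j-x_j$ and $D_j=D_j(x)$. From $\Delta_{j+1}=b_j'-b_j-(2x_j+\Delta_j)\Delta_j$ we get
\[
\frac{|\Delta_{j+1}|}{D_{j+1}}\le\frac{s'}{D_{j+1}}+\Big(1+\frac{|\Delta_j|}{2|x_j|}\Big)\frac{|\Delta_j|}{D_j}.
\]
By induction, $|\Delta_j|/D_j\le he^{hA_j(x)}\le2h$ for $j\le n$. Hence $\sum_{j<n}|\Delta_j/x_j|\le2hA_n(x)\le1/5$. All the claims follow, since $D_j(y)/D_j(x)=\prod_{i<j}(1+\Delta_i/x_i)$.
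\end{proof}

We call $n$ an \emph{$M$-hyperbolic time} for $(x,\ub)$ if $Z_n(x,1)\le e^M$. By the lemma, at such a time a neighborhood of $x$ is mapped with bounded distortion onto an interval of length comparable to $e^{-M}$. This is the only feature of the hyperbolic times of \cite{AA} that we keep.

The next lemma goes back to Guckenheimer \cite{G}.

\begin{lemma}\label{l.record}
All cycles of $f$ are repelling. If an $f$-orbit in $I$ satisfies $|x_n|\le|x_j|$ for all $j<n$, then $D_n(x)\ge1$.
\end{lemma}

\begin{proof}
By Singer's theorem \cite[\S II.6]{MS}, a non-repelling cycle would attract the critical orbit, and \eqref{e.S} forbids this. Cutting the orbit at the successive minima of $|x_j|$, we may assume $|x_n|\le|x_0|<|x_j|$ for $0<j<n$. If $|x_n|=|x_0|$, then $x_n$ has period $n$ and we are done.

Otherwise $x$ lies in a component of the bounded open set
\[
\{y: |f^n(y)|<|y|<|f^j(y)|\text{ for }0<j<n\},
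\]
on which $f^n$ has no critical point. At an endpoint $y$ of this component there is a least $j\in[1,n]$ with $|f^j(y)|=|y|$. Then $f^j(y)$ is periodic, and $|f^i(y)|>|y|$ unless $j$ divides $i$. So $j$ divides $n$ and $|Df^n(y)|>1$. We conclude by the minimum principle for maps with negative Schwarzian derivative \cite[\S II.6]{MS}.
\end{proof}

The \emph{critical orbit} of $\ub$ is $v_0=b_0$, $v_{j+1}=b_{j+1}-v_j^2$, and we write $d_j=\prod_{i<j}|2v_i|$. Let $v_j^*$ and $d_j^*$ correspond to the constant sequence $a_*$. By \eqref{e.S} we may fix $K\ge1$ such that $d_j^*\ge2K^{-1}e^{\sqrt j}$ and $|v_j^*|\ge2K^{-1}e^{-j^{1/4}}$ for all $j\ge0$. An index $j$ is \emph{good} for $\ub$ if
\[
d_j\ge K^{-1}e^{\sqrt j}\qquad\text{and}\qquad |v_j|\ge K^{-1}e^{-j^{1/4}} .
\]
Next we fix $0<\delta<1/e$ so small that
\begin{equation}\label{e.delta}
e^{r/4}\ge20K^2(10r^2+1)^2\exp\big((10r^2)^{1/4}\big)\qquad\text{for all } r\ge\log(1/\delta).
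\end{equation}

\begin{lemma}\label{l.free}
There are a compact interval $W$ with $a_*$ in its interior, and $\lambda>0$, $C_1\ge1$, such that the following holds for $\ub\in W^\NN$ and $x\in I$. The orbit of $x$ stays in $I$. If $|x_j|\ge\delta$ for all $j<n$, then
\[
D_n(x)\ge C_1^{-1}e^{\lambda n}\qquad\text{and}\qquad A_n(x)\le C_1D_n(x).
\]
If in addition $|x_n|<\delta$, then $D_n(x)\ge e^{\lambda n}/2$.
\end{lemma}

\begin{proof}
By Ma\~n\'e's theorem \cite[\S III.5]{MS}, there is $m$ such that $|Df^m|\ge8$ along every piece of $f$-orbit of length $m$ in $I\setminus(-\delta,\delta)$. By compactness, if $W$ is small, then $D_m\ge4$ along all such pieces driven by sequences in $W$. By compactness and Lemma~\ref{l.record}, we may also assume $D_l\ge3/4$ for every piece of length $l<m$ that stays outside $(-\delta,\delta)$ and then lands in it.

Cutting the orbit into pieces of length $m$ and a final shorter one, we obtain both lower bounds, with $e^{\lambda m}=3/2$. Finally, $A_n(x)/D_n(x)=\sum_{j<n}(|x_j|D_{n-j}(x_j))^{-1}$ is dominated by a geometric series.
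\end{proof}

From now on $\ub\in W^\NN$. Suppose that $0<|x_t|=e^{-r}<\delta$, and let $v_j,d_j$ refer to the shifted sequence $(b_t,b_{t+1},\dots)$. The \emph{bound period} $\ell$ is the least $j\ge0$ that either is not good for this sequence or satisfies
\begin{equation}\label{e.sep}
e^{-2r}\frac{d_j}{|v_j|}>\frac1{20(j+1)^2}.
\end{equation}
The return at time $t$ \emph{succeeds} if $\ell$ is good, and \emph{fails} otherwise. We put $t^+=t+\ell+1$, and let $t'\le\infty$ be the first $n\ge t^+$ with $|x_n|<\delta$.

\begin{lemma}\label{l.cycle}
Write $Z_n=Z_n(x,z)$ and let $Y\ge\max\{\log Z_t,3r/4\}$. Then $\ell\le10r^2$, and
\begin{equation}\label{e.inside}
Z_n\le C\exp\big(Y+2r-\lambda\max\{n-t^+,0\}\big)+C\qquad\text{for } t<n\le t'.
\end{equation}
If $t'<\infty$, then
\begin{equation}\label{e.cycle}
\log Z_{t'}\le\max\big\{\log 2C_1,\ Y+g-\lambda(t'-t^+)\big\},
\end{equation}
where $g=-r/4$ if the return succeeds and $g=3r$ if it fails.
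\end{lemma}

\begin{proof}
For $j<\ell$ we have $K^{-1}e^{\sqrt j}\le d_j\le e^{2r}$, so $\sqrt j\le3r$. Hence $\ell\le10r^2$.

We have $|x_{t+1}-v_0|=e^{-2r}$ and $e^{-2r}A_\ell(v_0)\le\sum_j1/(20(j+1)^2)\le1/10$. So Lemma~\ref{l.dist} applies, and for $j\le\ell$ it gives $D_{j+1}(x_t)\ge e^{-r}d_j$ and $A_{j+1}(x_t)\le2e^r$. Therefore
\[
Z_{t+j+1}\le(e^Y+2e^r)\,e^r/d_j\qquad\text{for } j\le\ell .
\]
The indices $j<\ell$ are good, and $d_\ell=|2v_{\ell-1}|d_{\ell-1}$ if $\ell\ge1$. Thus $d_j\ge K^{-2}$ for all $j\le\ell$, and $Z_n\le3K^2e^{Y+2r}$ for $t<n\le t^+$.

If the return succeeds, then \eqref{e.sep} holds at $j=\ell$, and \eqref{e.delta} gives $d_\ell\ge e^{7r/4}$. In this case
\[
Z_{t^+}\le e^{Y-3r/4}+2e^{r/4}\le3e^{Y-r/2}.
\]
By Lemma~\ref{l.free}, $Z_n\le C_1e^{-\lambda(n-t^+)}Z_{t^+}+C_1$ for $t^+\le n\le t'$, and $Z_{t'}\le2e^{-\lambda(t'-t^+)}Z_{t^+}+C_1$. Since $12K^2\le e^{r/4}$, both \eqref{e.inside} and \eqref{e.cycle} follow.
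\end{proof}

We now let the $b_j$ be independent, with a common law $\nu$ on $W$, and write $\PP=\nu^\NN$. Put
\[
\alpha=10^4,\qquad p=3\alpha,\qquad q=7^{-p}/16 .
\]

\begin{definition}
The law $\nu$ is \emph{$n$-tame} if, with probability at least $1-q$, all indices $j<n$ are good for $\ub$. It is \emph{tame} if it is $n$-tame for every $n$.
\end{definition}

Given an integer $M$, put $T=M^6$ and $Z_n^M(x)=Z_n(x,e^{M^2})$. We say that $(x,\ub)$ is \emph{$M$-controlled} if
\[
Z_n^M(x)\le e^{M^3}\ \text{ for all } n\le T,\qquad\text{and}\qquad Z_T^M(x)\le e^M .
\]
A time $n$ is \emph{exceptional} if $Z^M_n(x)<\infty$ and $|x_n|Z_n^M(x)\le e^{-\sqrt M}$. Let $n_*\le\infty$ be the first exceptional time.

\begin{proposition}\label{p.control}
Let $M$ be large, let $\nu$ be $T$-tame, and let $x\in I$. Outside an event of probability at most $M^{-\alpha}$, the following holds: $Z_n^M(x)\le e^{M^3}$ for all $n\le\min\{T,n_*\}$, and $(x,\ub)$ is $M$-controlled if $n_*>T$.
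\end{proposition}

\begin{proof}
Write $Z_n=Z_n^M(x)$. Let $t_0$ be the first $n\ge0$ with $|x_n|<\delta$, and let $t_{j+1}=t_j'$. These are stopping times for the filtration $\mathcal F_n=\sigma(b_0,\dots,b_{n-1})$. Call $j$ \emph{active} if $t_j\le T$ and $t_j<n_*$. For active $j$ put
\[
r_j=-\log|x_{t_j}|,\qquad Y_j=\max\{\log Z_{t_j},3\sqrt M\}.
\]
As $t_j$ is not exceptional, $r_j\le Y_j+\sqrt M\le\frac43Y_j$. So Lemma~\ref{l.cycle} applies with $Y=Y_j$.

Call an active index \emph{high} if $\log Z_{t_j}>3\sqrt M$, and \emph{low} otherwise. We split the active indices into excursions. The initial excursion is the maximal, possibly empty, run of high indices starting at $0$. Every other excursion consists of a low index $i$ and the maximal run of high indices after it. Along an excursion define
\[
X_j=Y_j+M^{-3}(t_j-s),
\]
where $s=0$ for the initial excursion and $s=t_i$ for the others. Put $X_j=0$ once the excursion is over. The first value is $3\sqrt M$ if the excursion starts at a low index. For the initial excursion it is at most $2M^2$, because $Z_{t_0}\le2e^{M^2-\lambda t_0}+C_1$ by Lemma~\ref{l.free}.

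We claim that $X_j^p$, stopped when $X_j$ reaches $M^{5/2}$, is a supermartingale for $(\mathcal F_{t_j})_j$. Suppose $0<X_j<M^{5/2}$. Then $r_j\le\frac43M^{5/2}$, so the bound period is at most $10r_j^2\le18M^5<T$. By tameness and the strong Markov property, the return fails with conditional probability at most $q$. If $t_{j+1}$ is finite, then for large $M$
\[
M^{-3}(t_{j+1}-t_j)\le r_j/8+\lambda(t_{j+1}-t_j^+).
\]
Hence \eqref{e.cycle} gives $X_{j+1}\le X_j-r_j/8$ after a success, and $X_{j+1}\le X_j+4r_j$ after a failure. These bounds also hold if $X_{j+1}=0$.

Let $y=r_j/X_j\in[0,4/3]$. We have $(1-y/8)^p\le1-y/8$ and, by convexity, $(1+4y)^p\le1+7^py$. So
\[
\EE(X_{j+1}^p\mid\mathcal F_{t_j})\le X_j^p\big(1-(1-q)y/8+q7^py\big)\le X_j^p,
\]
which proves the claim.

We apply the maximal inequality at level $M^{5/2}$ to the initial excursion, and at level $M/10$ to the others, of which there are at most $T+1$. Outside an event of probability
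\[
(2M^{-1/2})^p+(T+1)(30M^{-1/2})^p\le M^{-\alpha},
\]
every active $j$ satisfies $Y_j+M^{-3}t_j<M^{5/2}$ or $Y_j<M/10$. In particular $Y_j<M^{5/2}$ always, and $Y_j<M/10$ if $t_j\ge T/2$.

Now let $n\le\min\{T,n_*\}$. If $n\le t_0$, then $Z_n\le C_1e^{M^2-\lambda n}+C_1$, which gives both conclusions. Otherwise $t_j<n\le t_{j+1}$ for some active $j$, and \eqref{e.inside} yields
\[
Z_n\le C\exp\big(4Y_j-\lambda\max\{n-t_j^+,0\}\big)+C\le e^{M^3}.
\]
Finally take $n=T$. If $t_j\ge T/2$, then $4Y_j\le2M/5$. If $t_j<T/2$, then $T-t_j^+\ge T/4$ while $4Y_j\le4M^{5/2}$. In both cases $Z_T\le e^M$.
\end{proof}

\section{Stationary measures}\label{s.stat}

In this section $\nu$ is any tame law on $W$, and no constant depends on it. We use the Vitali covering lemma in the following form. If each point of a subset of an interval $J$ is the centre of an interval of radius at most $s$, then countably many of these intervals cover the subset and have total length at most $5|J|+2s$.

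\begin{lemma}\label{l.leb}
For large $M$ and every interval $J$,
\[
(\Leb\times\PP)\{(x,\ub): x\in J\cap I,\ (x,\ub)\text{ is not $M$-controlled}\}\le2M^{-\alpha}\big(|J|+e^{-M^2}\big).
\]
\end{lemma}

\begin{proof}
Fix $\ub$ and $n\le T$, and let $E$ be the set of $x\in J\cap I$ for which $n$ is exceptional. For $x\in E$, let $B$ be the interval centred at $x$ with radius $1/(10(e^{M^2}+A_n(x)))$. By Lemma~\ref{l.dist}, on $B$ the map $y\mapsto y_n$ is monotone, its derivative has modulus at least $\frac23D_n(x)$, and $Z_n^M(y)\ge Z_n^M(x)/3$. So $|y_n|\le3e^{-\sqrt M}/Z_n^M(x)$ for $y\in E\cap B$, and
\[
\Leb(E\cap B)\le45e^{-\sqrt M}|B|.
\]
By the covering lemma, $\Leb(E)\le Ce^{-\sqrt M}(|J|+e^{-M^2})$. Now sum over $n\le T$ and use Proposition~\ref{p.control}.
\end{proof}

Let $\mathbf P$ be the product of normalized Lebesgue measure on $I$ with $\PP$, and let $\mathbf E$ be its expectation. In the rest of this section $Z_n=Z_n(x,1)$.

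\begin{proposition}\label{p.tail}
For all $n\ge0$ and all integers $M\ge1$,
\[
u_n(M):=\mathbf P(n\text{ is not an $M$-hyperbolic time})\le CM^{-2}.
\]
\end{proposition}

\begin{proof}
We may assume that $M$ is large. We first show that, for every $k$,
\begin{equation}\label{e.window}
\mathbf P\big(Z_k\le e^{M^2}\text{ and the orbit of $x_k$ is not $M$-controlled}\big)\le CM^{-\alpha}.
\end{equation}
Fix $b_0,\dots,b_{k-1}$. If $Z_k\le e^{M^2}$ at $x$, let $B$ be the interval centred at $x$ with radius $e^{-M^2}/(10D_k(x))\le1/10$. By Lemma~\ref{l.dist}, $y\mapsto y_k$ maps $B$ with bounded distortion onto an interval of length comparable to $e^{-M^2}$. By Lemma~\ref{l.leb}, the pairs $(y,(b_j)_{j\ge k})$ with $y\in B\cap I$ and $y_k$ not controlled have measure at most $CM^{-\alpha}|B|$. The covering lemma gives \eqref{e.window}.

If $Z_k\le e^{M^2}$, then $Z_{k+j}\le Z_j^M(x_k)$ by \eqref{e.cocycle}. Applying \eqref{e.window} at $k=0,T,2T,\dots$, and then at $k=n-T$, we get
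\[
u_n(M^3)\le C(n+1)M^{-\alpha},\qquad u_n(M)\le u_{n-M^6}(M^2)+CM^{-\alpha}\quad(n\ge M^6).
\]
Use the second inequality at the scales $M,M^2,M^4,\dots$, until the remaining time $n'$ is less than $M_*^6$, where $M_*\ge M$ is the current scale. The first inequality, at scale $\lfloor M_*^{1/3}\rfloor$, then gives $u_{n'}(M_*)\le CM_*^{6-\alpha/3}$. Adding these terms proves the proposition.
\end{proof}

\begin{proposition}\label{p.measure}
There is a unique absolutely continuous probability $\mu=\rho\,dx$ on $I$ with $\mu=\int(f_b)_*\mu\,d\nu(b)$. For all integers $M\ge1$ and all $|h|\le e^{-2M}$,
\begin{equation}\label{e.modulus}
\|\rho(\cdot+h)-\rho\|_1\le CM^{-2}\qquad\text{and}\qquad \mu\big((-e^{-M},e^{-M})\big)\le CM^{-2}.
\end{equation}
For $\mathbf P$ almost every $(x,\ub)$, the averages $\frac1n\sum_{j<n}\delta_{x_j}$ converge to $\mu$ and $\frac1n\log D_n(x)\to\int\log|2y|\,d\mu\ge\chi_0$. Here $\chi_0>0$ does not depend on $\nu$.
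\end{proposition}

\begin{proof}
\emph{Existence.} The law of $x_n$ under $\mathbf P$ has density
\[
\rho_n(y)=\frac1{|I|}\int\sum_{x\in I:\,x_n=y}\frac1{D_n(x)}\,d\PP(\ub).
\]
Let $M$ be large. Define $\tilde\rho_n\le\rho_n$ by keeping only those $x$ that have $n$ as an $M$-hyperbolic time and lie at distance at least $2e^{-M}$ from $\partial I$. By Proposition~\ref{p.tail}, $\int\tilde\rho_n\ge1-CM^{-2}$.

For such an $x$ and $|h|\le e^{-2M}$, apply Lemma~\ref{l.dist} with $s=2|h|/D_n(x)\le2e^{-M}$. It gives $x'\in I$, in the same interval of monotonicity of the $n$th iterate as $x$, with
\[
x_n'=x_n+h\qquad\text{and}\qquad D_n(x')\le\exp(8e^{-M})D_n(x).
\]
Distinct preimages $x$ of $y$ give distinct points $x'$, so $\rho_n(y+h)\ge\exp(-8e^{-M})\tilde\rho_n(y)$. Hence
\[
\|\rho_n(\cdot+h)-\rho_n\|_1=2\int\big(\rho_n-\rho_n(\cdot+h)\big)^+\le CM^{-2}.
\]
Also, $|x_n|<e^{-M}$ implies $Z_{n+1}>e^M$ by \eqref{e.cocycle}. So every $\rho_n$ satisfies \eqref{e.modulus}. By the Kolmogorov--Riesz theorem, a subsequence of $\frac1n\sum_{j<n}\rho_j$ converges in $L^1$. Its limit $\rho$ is stationary and satisfies \eqref{e.modulus}.

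\emph{Exponent.} We have
\begin{equation}\label{e.growth}
1+A_{j+1}=(1+A_j)\Big(1+\frac1{|x_j|Z_j}\Big)\ge(1+A_j)\Big(1+\frac1{2Z_j}\Big).
\end{equation}
By Proposition~\ref{p.tail}, there is $\chi_0>0$ with $\mathbf E\log(1+1/(2Z_j))\ge\chi_0$ for all $j$, and $\mathbf E\log Z_n\le C$. Since $D_n=(1+A_n)/Z_n$, we get $\mathbf E\log D_n\ge\chi_0n-C$. The second bound in \eqref{e.modulus} makes $\log|2y|$ uniformly integrable with respect to the $\rho_j$. Therefore $\int\log|2y|\,d\mu\ge\chi_0$.

Proposition~\ref{p.tail} also shows that $\liminf Z_n<\infty$ almost surely. By \eqref{e.growth}, $A_n\to\infty$ almost surely, and so $D_n\to\infty$ in probability.

\emph{Ergodicity.} Let $F(x,\ub)=(f_{b_0}(x),(b_{j+1})_j)$, and let $\mathcal B=F^{-1}\mathcal B$ be a Borel set with $\mathbf P(\mathcal B)>0$. Put $\psi(x)=\PP\{\ub:(x,\ub)\in\mathcal B\}$. Then $\psi(x)=\int\psi(f_b(x))\,d\nu(b)$, so $\psi$ is even. By the martingale convergence theorem, $\psi(x_n)\to1_{\mathcal B}(x,\ub)$ almost surely.

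By Fubini's and Egorov's theorems, there are $\ub$ and a set $E\subset I$ of positive measure on which $\psi(x_n)\to1$ uniformly and $\liminf Z_n<\infty$. Take a density point $x\in E$, and $M$ such that $x$ has infinitely many $M$-hyperbolic times $n$. Along these times $D_n(x)\to\infty$. The intervals centred at $x$ with radius $e^{-M}/(10D_n(x))$ shrink to $x$. They are mapped with bounded distortion onto intervals of length at least $e^{-M}/10$, on which the mean of $\psi$ tends to $1$. Passing to a limit, we find a compact interval $J\subset I$ of positive length on which $\psi=1$ almost everywhere.

It follows that, for almost every $\ub$ and all $n$, we have $\psi=1$ almost everywhere on the $n$th image of $J$. With positive probability, one of these images contains $0$. Indeed, otherwise all iterates would almost surely be monotone on $J$, so that $\int_JD_n\le|I|$, contradicting $D_n\to\infty$ in probability. As $\psi$ is even, $\psi=1$ almost everywhere near $0$. The same cannot be true of $1-\psi$, so the complement of $\mathcal B$ is $\mathbf P$-null.

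Thus every $F$-invariant set has $\mathbf P$-measure $0$ or $1$. In particular the invariant measure $\mu\times\PP\ll\mathbf P$ is ergodic. By Birkhoff's theorem, the stated limits hold on a set of positive $\mathbf P$-measure. This set is invariant, apart from the null set of orbits through $0$, so it has full measure. Any other absolutely continuous stationary probability would have the same time averages, and so equals $\mu$.
\end{proof}

\section{The random critical orbit}\label{s.crit}

We return to the orbits \eqref{e.orbit}, with $b_j=a+\ep\xi_j\in W$. Constants may now also depend on $\eta$. Condition \eqref{e.NC} concerns scales far below $\ep$. At scales above $\ep$ we use the following estimate of Littlewood--Offord type.

\begin{lemma}\label{l.coarse}
If $\eta$ is not a Dirac mass, there are $c,C>0$ such that, for all $x\in I$, $n\ge1$ and $U>0$, and with $Z_n=Z_n(x,1/\ep)$,
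\[
\PP\big(|x_n|Z_n\le e^{-U}\ \text{ and }\ \ep Z_n\le e^{-U}\big)\le C(ne^{-U})^c .
\]
\end{lemma}

\begin{proof}
We may assume $e^U>900n$. Bars will refer to orbits of the deterministic map $f_a$. Call a point $y$ \emph{$m$-rigid} if
\[
\ep\,\bar A_m(y)\sum_{i=1}^m\frac1{\bar D_i(y)}\le\frac1{10}.
\]
Every point is $0$-rigid. Let $\tau$ be the first $j$ such that $x_j$ is $(n-j)$-rigid. This is a stopping time. Put $m=n-\tau$ and
\[
w_i=\ep\,\frac{\bar D_m(x_\tau)}{\bar D_i(x_\tau)}\quad(1\le i\le m),\qquad w_*=\max_iw_i .
\]
Then $w_m=\ep$ and $w_{i-1}\le4w_i$. Given $x_\tau$, regard $x_n$ as a function of $(\xi_\tau,\dots,\xi_{n-1})\in[-1,1]^m$. By Lemma~\ref{l.dist}, on the whole cube,
\begin{equation}\label{e.partial}
\tfrac49w_i\le\Big|\frac{\partial x_n}{\partial\xi_{\tau+i-1}}\Big|\le\tfrac94w_i .
\end{equation}

We claim that on the event in the statement, $m\ge1$ and $w_*\ge1/(900nZ_n)$. If $\tau=0$, then $w_1\ge\ep D_n(x)/6\ge1/(6Z_n)$.

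If $\tau\ge1$, then $y=x_{\tau-1}$ is not $(m+1)$-rigid. By Lemma~\ref{l.dist}, with the random orbit of $y$ as the reference orbit,
\[
\ep A_{m+1}(y)\sum_{i=1}^{m+1}\frac1{D_i(y)}>\frac1{100}.
\]
Since $A_{m+1}(y)/D_{m+1}(y)\le Z_n$, one of the numbers $\ep D_m(x_\tau)/D_i(x_\tau)$, $0\le i\le m$, exceeds $1/(100nZ_n)$. For $m=0$ this contradicts $\ep Z_n\le e^{-U}$. For $m\ge1$ each of these numbers is at most $9w_*$. The claim follows.

So on that event $\max\{|x_n|,\ep\}\le\varrho:=900ne^{-U}w_*$. The number $\varrho$ is determined at time $\tau$. We condition on the past up to $\tau$, assume $\ep\le\varrho$, and bound the probability that $|x_n|\le\varrho$.

Choose $0<\kappa<1$ such that every interval of length $\kappa$ has $\eta$-measure at most $1-\kappa$. Let $Q=81/\kappa$ and $k=\lfloor\log_Q(e^U/(900n))\rfloor$. For $1\le l\le k$ we have $\ep<\varrho Q^l\le w_*$, so there is an index $i_l$ with $\varrho Q^l\le w_{i_l}\le4\varrho Q^l$. Write $\zeta_l=\xi_{\tau+i_l-1}$, and fix all the other variables.

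Suppose that two choices $\zeta,\zeta'$ both give $|x_n|\le\varrho$ and agree in all coordinates above $l$. By \eqref{e.partial},
\[
\tfrac49\varrho Q^l|\zeta_l-\zeta_l'|\le2\varrho+18\varrho\sum_{1\le l'<l}Q^{l'}\le36\varrho Q^{l-1},
\]
that is, $|\zeta_l-\zeta_l'|\le\kappa$. Thus each coordinate is confined, given the higher ones, to an interval of length $\kappa$. The probability is at most $(1-\kappa)^k\le C(ne^{-U})^c$.
\end{proof}

\begin{proposition}\label{p.tame}
Let $\eta$ be non-concentrating. If $\ep$ is small and $|a-a_*|\le\ep$, then the law $\nu$ of $a+\ep\xi_0$ is tame.
\end{proposition}

\begin{proof}
Let $\Lambda=\log(1/\ep)$. Along the critical orbit write $Z_n=Z_n(v_0,1/\ep)$.

\emph{The initial segment.} Let $S=\sum_{j\ge0}1/d_j^*$, and let $N$ be the least $n$ with
\[
2\ep S\,\frac{d_n^*}{|v_n^*|}>\frac1{20(n+1)^2}.
\]
By \eqref{e.S} and $d_n^*\le4^n$, we have $C^{-1}\Lambda\le N\le C\Lambda$. Since $|b_j-a_*|\le2\ep$, Lemma~\ref{l.dist} compares $(v_j)$ with $(v_j^*)$ up to time $N$, for every noise sequence. Hence all $j<N$ are good, $A_N(v_0)\le1/\ep$, and
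\[
d_N\ge\tfrac23d_N^*\ge\frac{|v_N^*|}{60\ep S(N+1)^2}.
\]
By \eqref{e.S}, for small $\ep$ we obtain $d_N\ge\exp(N^{3/4})$ and $Z_N\le\Lambda^C$.

\emph{Windows.} Define $k_0=N$ and $k_{i+1}=k_i+M_i^6$, where
\[
M_i=\lfloor\Lambda^{1/40}\rfloor\ \text{ if } k_i<\Lambda^{200},\qquad M_i=\lfloor k_i^{1/30}\rfloor\ \text{ otherwise}.
\]
For small $\ep$ the $M_i$ are large and non-decreasing, and $M_i\le k_i^{1/30}$. Let $\mathcal E_i$ be the event that all $j<k_i$ are good and that
\[
d_{k_l}\ge\exp(k_l^{3/4})\quad\text{and}\quad Z_{k_l}\le e^{M_l^2}\qquad\text{for all } l\le i .
\]
It depends only on $b_0,\dots,b_{k_i}$, and $\PP(\mathcal E_0)=1$.

Write $k=k_i$, $M=M_i$ and $T=M^6\le k^{1/5}$. Suppose that $\mathcal E_i$ holds and that the orbit of $v_k$ is $M$-controlled. Then $Z_{k+T}\le e^M\le e^{M_{i+1}^2}$, and
\[
d_{k+T}\ge e^{M^2-M}d_k\ge e\,d_k\ge\exp\big((k+T)^{3/4}\big).
\]
For $j<T$ we have $d_{k+j}\ge e^{-M^3}d_k$, and $|v_{k+j}|\ge e^{-M^3}$ by \eqref{e.cocycle}. As $M^3\le k^{1/10}$, all these indices are good. So $\mathcal E_{i+1}$ holds.

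Assume now that $\PP(\mathcal E_i)\ge1-q$. Then $\nu$ is $k$-tame, hence $T$-tame, and Proposition~\ref{p.control} applies to the orbit of $v_k$. Up to an event of probability $M^{-\alpha}$, on $\mathcal E_i\setminus\mathcal E_{i+1}$ this orbit has an exceptional time $j\le T$ with $Z_j^M(v_k)\le e^{M^3}$. We estimate the probability of this for each $n=k+j$.

If $k<\Lambda^{200}$, we use $Z_n\le Z_j^M(v_k)$. It gives $|v_n|Z_n\le e^{-\sqrt M}$ and $\ep Z_n\le\ep e^{M^3}\le e^{-\sqrt M}$. By Lemma~\ref{l.coarse}, the probability is at most $C(ne^{-\sqrt M})^c$.

If $k\ge\Lambda^{200}$, we use $Z_j^M\ge1/8$. It gives $|v_n|\le8e^{-\sqrt M}\le e^{-R}$, where $R=n^{1/60}/2$. Here $\Lambda^2\le R\le n$. By \eqref{e.NC}, applied to the starting point $v_{n-\ell}$, the probability is at most $R^{-100}\le Cn^{-5/3}$.

The sum of all these bounds, over all windows, is at most
\[
C\Lambda^{200}\Big(\Lambda^{-\alpha/40}+\big(\Lambda^{200}e^{-\sqrt{M_0}}\big)^c\Big)+C\sum_{n\ge\Lambda^{200}}\big(n^{-\alpha/30}+n^{-5/3}\big).
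\]
This is less than $q$ for small $\ep$. By induction, $\PP(\mathcal E_i)\ge1-q$ for every $i$, and so $\nu$ is tame.
\end{proof}

\section{Stochastic stability}

We can now prove Theorem~\ref{t.A}. Items 1 and 2 follow from Propositions~\ref{p.tame} and \ref{p.measure}. The Dirac mass at $a_*$ is also tame, by the choice of $K$. So Proposition~\ref{p.measure} shows that $f$ has a unique absolutely continuous invariant probability $\mu_*$.

Let $\ep_n\to0$ and $|a_n-a_*|\le\ep_n$. The constant in \eqref{e.modulus} does not depend on the law, so the densities of the measures $\mu_{a_n,\ep_n}$ are relatively compact in $L^1$. For continuous $\varphi$,
\[
\int\varphi\,d\mu_{a_n,\ep_n}=\iint\varphi\big(f_{a_n+\ep_n\xi}(x)\big)\,d\eta(\xi)\,d\mu_{a_n,\ep_n}(x),
\]
and $f_{a_n+\ep_n\xi}\to f$ uniformly. Hence every limit density is $f$-invariant, and must be the density of $\mu_*$. This proves convergence in $L^1$, uniformly in $a$. The exponents converge because the second bound in \eqref{e.modulus} makes $\log|2y|$ uniformly integrable. \qed

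\section{Applications}\label{s.app}

It remains to verify \eqref{e.NC} for concrete laws. We keep the notation $\Lambda=\log(1/\ep)$.

\subsection{Continuous laws}

Suppose that $\eta(J)\le C\big|\log|J|\big|^{-101}$ for all intervals with $|J|\le1/2$. This holds for the Cantor measure, for example. The condition $|x_1|\le e^{-R}$ confines $\xi_0$ to an interval of length $2e^{\Lambda-R}$. For $R\ge\Lambda^2$ and small $\ep$, its probability is at most $C(R-\Lambda-1)^{-101}\le R^{-100}$. So $\eta$ is non-concentrating, with $\ell=1$.

\subsection{Lattice laws}

Here one step is not enough, since an atom may send a point exactly to $0$. Put $u=\ep/L$, so that the maps become
\[
g_k(x)=a+uk-x^2,\qquad k\in\ZZ,\ |k|\le L .
\]
For a word $w=(k_1,\dots,k_\ell)$, let $g_w=g_{k_\ell}\circ\dots\circ g_{k_1}$. We first count exact hits of the critical point for algebraic parameters, and then reduce near hits to exact ones.

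\subsubsection{Exact hits}

Let $a,u\in\overline\QQ$ with $u\ne0$. Call $y\in\overline\QQ$ \emph{precritical} if $g_w(y)=0$ for some non-empty word $w$.

\begin{lemma}\label{l.exact}
There is an absolute constant $C_0$ such that, for all such $a,u$ and every $y_0\in\overline\QQ$, the set
\[
\Sigma=\{k\in\ZZ: |k|\le L,\ y_0+uk\text{ is precritical}\}
\]
has at most $C_0L^{4/5}$ elements.
\end{lemma}

\begin{proof}
We may assume $L>16$. We consider absolute values $|\cdot|$ on $\overline\QQ$ that extend the usual or a $p$-adic absolute value of $\QQ$; in this proof $p$ denotes a prime. For a precritical point $y$, let $\Delta=\min|y\pm\sqrt a|$. Note that one of the points $g_k(y)$ is precritical or zero.

\emph{Archimedean absolute values.} Put $t=L|u|$. If $|y|>1+\sqrt{|a|+t}$, then $|g_k(y)|>|y|$ for all $k$, so $y$ is not precritical. Hence a precritical $y$ satisfies
\[
\Delta\max\{\Delta,\sqrt{|a|}\}\le|y^2-a|\le1+\sqrt{|a|+t}+t\le\sqrt{|a|}+2(1+t).
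\]
The left side is at least $(\Delta^2+\Delta\sqrt{|a|})/2$, and this gives $\Delta\le2\sqrt{1+t}$. So the precritical points lie in two discs of that radius. If $|u|\ge L^{-1/2}$ for some archimedean absolute value, then
\[
\#\Sigma\le2\Big(1+\frac{4\sqrt{1+L|u|}}{|u|}\Big)\le2+12L^{3/4},
\]
and we are done. We therefore assume $|u|<L^{-1/2}$ for all of them.

\emph{Non-archimedean absolute values.} For each prime $p$, let $t_p$ be the maximum of $1$ and the values of $|u|$ over the absolute values above $p$. Then $t_p=1$ for all but finitely many $p$. The product formula, applied to the norm of $u$, gives
\begin{equation}\label{e.product}
\prod_pt_p\ge L^{1/2}.
\end{equation}

Suppose $t_p>1$, and choose an absolute value above $p$ with $|u|=t_p$. If $|y|^2>\max\{|a|,t_p\}$, then $|g_k(y)|=|y|^2>|y|$ for all $k$, so $y$ is not precritical. Hence a precritical $y$ satisfies
\[
\Delta\max\{\Delta,|2|\sqrt{|a|}\}\le|y^2-a|\le\max\{\sqrt{|a|},t_p\}.
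\]
This gives $\Delta\le\sqrt{t_p}$ if $t_p\ge\sqrt{|a|}$, and $\Delta\le1/|2|$ otherwise. So the precritical points lie in two discs of radius $\sqrt{t_p}/|2|$.

If $y_0+uk$ and $y_0+uk'$ lie in the same disc, then $|k-k'|\le1/(|2|\sqrt{t_p})$. Let $q_p$ be the least of $1,p,p^2,\dots$ with $q_p\ge|2|_p\sqrt{t_p}$. We have shown that $\Sigma$ meets at most two residue classes modulo $q_p$. This is trivially true also when $t_p=1$, since then $q_p=1$.

\emph{Conclusion.} By \eqref{e.product}, the integer $\prod_pq_p$ is at least $L^{1/4}/2$. If it has a prime factor $p\ge L^{1/4}/2$, then
\[
\#\Sigma\le2(1+2L/p)\le2+8L^{3/4}.
\]
Otherwise, multiplying its prime factors one at a time, we find a divisor $n$ with $L^{1/4}/2\le n\le L^{1/2}/4$. The set $\Sigma$ meets at most $2^{\omega(n)}$ classes modulo $n$, where $\omega(n)$ is the number of distinct primes dividing $n$. Since $2^{\omega(n)}\le C'n^{1/5}$ for an absolute constant $C'$,
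\[
\#\Sigma\le C'n^{1/5}\cdot\frac{3L}n\le C_0L^{4/5}.\qedhere
\]
\end{proof}

Set $\theta=2^{-1010}$ and $\theta_0=\theta/C_0$, and let $\eta$ be as in Theorem~\ref{t.B}. We give words of length $\ell$ the product probability. If $g_w(x)=0$, then the intermediate points $x_1,\dots,x_{\ell-1}$ are all precritical. By Lemma~\ref{l.exact} with $y_0=a-x_{j-1}^2$, the point $x_j$ is precritical with conditional probability at most $\theta$. Therefore
\begin{equation}\label{e.exact}
\PP\{w: g_w(x)=0\}\le\theta^{\ell-1}\qquad\text{for all } x,a,u\in\overline\QQ\text{ with } u\ne0 .
\end{equation}

\subsubsection{Near hits}

The \emph{height} of an integer polynomial is the logarithm of the largest modulus of its coefficients. We use the arithmetic Nullstellensatz in the following form.

\begin{theorem}[{Krick, Pardo and Sombra \cite[Theorem 1]{KPS}}]\label{t.KPS}
For each $n$ there is $c_n$ with the following property. Let $G_1,\dots,G_s\in\ZZ[X_1,\dots,X_n]$ have degree at most $d$, height at most $h$, and no common zero in $\mathbb C^n$. Then there are integer polynomials $P_i$ such that $\sum_iP_iG_i$ is a non-zero integer. The $P_i$ have degree at most $c_nd^n$ and height at most $c_nd^n(h+\log s+d)$.
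\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t.B}]
Since $\theta_0$ is small, $\eta$ is not a Dirac mass. Let $\ep$ be small, $R\ge\Lambda^2$, and $x,a\in[-2,2]$. Put
\[
u=\ep/L,\qquad \ell=\big\lfloor\tfrac1{10}\log_2R\big\rfloor,\qquad d=2^\ell\le R^{1/10}.
\]
Let $E$ be the set of words of length $\ell$ with $|g_w(x)|\le e^{-R}$. We claim that $\PP(E)\le\theta^{\ell-1}$. Suppose this is false.

For each $w$ we have $g_w(x)=G_w(x,a,u)$, where $G_w\in\ZZ[X,A,U]$ has degree at most $d$. Let $N_j\ge1$ be the sum of the moduli of the coefficients after $j$ steps. Then $N_0=1$ and $N_{j+1}\le N_j^2+L+1$, so by induction $(L+2)N_j\le(L+2)^{2^j}$. Hence $G_w$ has height at most $d\log(L+2)$.

By \eqref{e.exact}, the polynomials $G_w$, $w\in E$, together with $UV-1$, have no common zero in $\overline\QQ^4$. So they have none in $\mathbb C^4$. There are at most $(2L+1)^\ell+1$ of them. Theorem~\ref{t.KPS} gives an identity
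\[
n_0=P_0\cdot(UV-1)+\sum_{w\in E}P_wG_w,\qquad n_0\in\ZZ\setminus\{0\},
\]
in which the $P_w$ have degree at most $Cd^4$ and height at most $Cd^5$. Here $C$ depends only on $L$.

We evaluate this identity at $(x,a,u,1/u)$, whose coordinates have modulus at most $L/\ep$. The first term vanishes, and $|G_w|\le e^{-R}$ for $w\in E$. Using $\Lambda\le R^{1/2}$, we obtain
\[
1\le|n_0|\le\exp\big(Cd^4(d+\Lambda)-R\big)\le\exp\big(2CR^{9/10}-R\big).
\]
This is impossible for small $\ep$, because $R\ge\Lambda^2$ is then large. The claim follows, and
\[
\PP(E)\le\theta^{\ell-1}\le2^{2020}R^{-101}\le R^{-100}
\]
for small $\ep$. This is \eqref{e.NC}. The last assertion of the theorem follows from Theorem~\ref{t.A}.
\end{proof}

\subsection{Finite families of regular maps}

We finish with the proof of Corollary~\ref{c.C}. For large $L$ we have $1/(2L+1)\le\theta_0L^{-4/5}$, so Theorem~\ref{t.B} applies to the uniform law. Let
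\[
\mathcal U=\bigcup_{a_*\in\mathcal S}\{(a,\ep): |a-a_*|<\ep<\ep_0(a_*)\}.
\]
This set is open, its closure contains $\mathcal S\times\{0\}$, and Theorem~\ref{t.A} applies at each of its points.

Regular parameters are open and dense in $(1,2)$, by Graczyk and \'Swi\c atek \cite{GS} and Lyubich \cite{L}. Each of the finitely many maps $(a,\ep)\mapsto a+\ep k/L$ is continuous and open. Hence all $2L+1$ parameters are regular on an open and dense subset of $\mathcal U$. \qed

\end{document}
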